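\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\ep}{\hfill{\vrule height 10pt width 8pt depth 0pt}\medskip}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cN}{{\cal N}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\title{Spectral Universality of Unitary Network Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
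We consider unitary network models with independent Haar distributed coins on an arbitrary finite set of nodes $V$. We prove that the eigenvectors are equidistributed and that the local eigenvalue statistics are those of the circular unitary ensemble, as soon as the largest effective resistance $R$ of the underlying classical network is small and $R\log(1/R)\log|V|$ stays below an absolute constant. For quantum walks and multichannel Chalker--Coddington models on tori of dimension $d\geq2$, a polylogarithmic number of channels is enough. On $\bZ^d$, $d\geq 3$, random coins of polylogarithmically growing size yield absolutely continuous spectrum on the whole circle.
\end{abstract}

\section{Introduction}

Quantum walks, the Chalker--Coddington model and band matrices of CMV type share one structure: a particle moves through a network in discrete time, and at each node its internal state is mixed by a unitary matrix, the coin. Asch, Bourget and Joye \cite{abj} compared these models and showed that the absolutely continuous spectrum of a translation invariant network is stable under short range perturbations of the coins. One would like to know what remains of the extended states when every coin is random. Here the rigorous literature deals mostly with localization, in one dimension \cite{jm,asw} or close to a network made of closed loops \cite{j,abj2,jsw}. Extended states are known on trees \cite{hj}, and \cite{aj} contains lower bounds on the localization length of balanced walks.

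The physical answer goes back to Thouless \cite{th}: a disordered sample is a metal as long as its classical resistance, in units of $h/e^2$, is small. Its eigenvectors should then fill the sample, and its eigenvalues should obey random matrix statistics. See \cite{ef,fm}, and \cite{ta,ga} for unitary networks and quantum graphs. For Hermitian band matrices on a torus of side $L$, with $n$ orbitals per block, this has been proved for $n\geq L^{1+\epsilon}$ in dimension one \cite{yy,er}, see also \cite{ss}, and for $n\geq L^{\epsilon}$ in higher dimensions \cite{d2,d3}. In dimension $d\geq2$ the latter condition is exponentially far from the predicted one. In infinite volume, delocalization for the Anderson model in $d\geq3$ is the subject of the recent preprints \cite{oai,sa}.\\

In this paper we prove Thouless' criterion, up to logarithms, for networks with Haar distributed coins and \emph{arbitrary} geometry. The models and their classical resistances are introduced in Section \ref{models}. Theorem \ref{main} states that eigenvectors are equidistributed and that eigenvalues have sine kernel statistics under a single condition on the largest resistance. On a torus with $n$ channels per bond the condition holds, with $K=K(d)$, when
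\begin{equation}\label{thresholds}
n\geq K\log\log L\cdot\begin{cases}L\log L,&d=1,\\ (\log L)^2,&d=2,\\ \log L,&d\geq3.\end{cases}
\end{equation}
To our knowledge, random matrix statistics had not been established for a random model of finite range in dimension $d\geq2$ with a subpolynomial number of orbitals. The same method gives a lower bound of Ohmic form on the quantum conductance, Theorem \ref{ohm}, and absolutely continuous spectrum on $\bZ^d$, $d\geq3$, for coins of size $(\log|x|)^{2+\epsilon}$, Theorem \ref{ac}.

Two limitations should be stated at once. For $d\geq3$ a large \emph{fixed} $n$ is expected to suffice, in finite and in infinite volume; we do not prove this. Nor do we cover coins that are scalar phases.

Our tool is the elimination of the nodes one at a time, in random order. On average, closing a node with a random coin acts on the transition probabilities approximately as the star--mesh transformation, which preserves resistances. This is the voltage probe of B\"uttiker \cite{bu}. We close each node continuously, by a Brownian motion of the kind used in the DMPK theory of wires \cite{be}, and construct a supermartingale that controls all resistances during the process. The use of a random order is borrowed from the approximate Gaussian elimination of Kyng and Sachdeva \cite{ks}. Close in spirit is Sabot's work \cite{sa}, which relates the Anderson model with Cauchy potential to the $H^{2|2}$ model. To pass from conductance to spectrum we use the scattering form of the eigenvalue equation \cite{ds} at a single node. The Haar coin of that node supplies the random matrix, so that neither a local law nor Dyson Brownian motion is needed. The applications are collected in Section \ref{app}.

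\section{Unitary Network Models}\label{models}

For matrices, $\|\cdot\|$ is the Hilbert--Schmidt norm, $\|\cdot\|_\infty$ the operator norm and $\|\cdot\|_1$ the trace norm. The letter $K$ denotes constants that may change from line to line. They are absolute in Section \ref{secmain} and may depend on the model in Section \ref{app}.

\subsection{Random Coins and Classical Resistances}

\begin{defin}
A network consists of a finite set $V$ of at least two nodes and a unitary operator $S$ on $\cH=\bigoplus_{x\in V}\cH_x$, where $\cH_x=\bC^{n_x}$. The associated random unitary is
\[
U=S{\bf C},\qquad {\bf C}=\bigoplus_{x\in V}C_x,
\]
where the coins $C_x$ are independent and Haar distributed on $U(n_x)$.
\end{defin}
We write $N=\dim\cH$, $\Pi_x$ for the projection onto $\cH_x$, and $S_{xy}$ for the blocks of $S$. Real functions on $V$ are identified with block diagonal operators.

\begin{defin}
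The classical network of $S$ has the conductances $c_{xy}=\frac12(\|S_{xy}\|^2+\|S_{yx}\|^2)$ and the Dirichlet form
\[
\cD(v)=\frac12\sum_{x,y}\|S_{xy}\|^2(v_x-v_y)^2 .
\]
Its effective resistances are defined by $1/r_{xy}=\min\{\cD(v):v_x=1,\ v_y=0\}$. We set
\[
R=\max_{x\neq y}r_{xy},\qquad \varrho=R\log(2+1/R),
\]
and assume that $R$ is finite.
\end{defin}
By unitarity, the degree of a node satisfies
\begin{equation}\label{degree}
\sum_{a\neq x}c_{xa}=n_x-\|S_{xx}\|^2\geq1/r_{xy}\qquad(y\neq x).
\end{equation}
In particular $n_x\geq1/R$. We use Thomson's principle, Rayleigh monotonicity, the maximum principle and the triangle inequality for resistances without further comment, see \cite{lp}.

\subsection{Closing Nodes}

Let $V=B\sqcup B'$. To close the nodes of $B$ is to impose $\phi_B={\bf C}_B\psi_B$ in the equation $\psi=S\phi$. This gives $\psi_{B'}=S^B\phi_{B'}$, where
\[
S^B=S_{B'B'}+S_{B'B}{\bf C}_B(1-S_{BB}{\bf C}_B)^{-1}S_{BB'} .
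\]
The inverse exists almost surely, since it exists for all but finitely many of the multiples $e^{i\alpha}{\bf C}_B$. The operator $S^B$ is unitary because $\|\phi_B\|=\|\psi_B\|$, and nodes may be closed successively in any order. Replacing ${\bf C}_B$ by $z{\bf C}_B$ gives a rational function of $z$ without poles in the closed unit disc. Its mean value property yields
\begin{equation}\label{mean}
\bE\, S^B=S_{B'B'}.
\end{equation}
The \emph{quantum conductance} between two nodes is
\[
g_{xy}=\big\|\big(S^{V\setminus\{x,y\}}\big)_{xy}\big\|^2 .
\]
It equals $g_{yx}$, and it is the inverse resistance of the two node network $S^{V\setminus\{x,y\}}$.

\subsection{Examples}\label{examples}

The models of \cite{abj} have the following versions with $n$ channels.

\emph{Quantum walk.} Take $V=(\bZ/L\bZ)^d$, $L\geq3$, and $\cH_x=\bC^{2d}\otimes\bC^n$. The shift $S$ moves each of the $2d$ copies of $\bC^n$ one step in its own lattice direction. Then $c_{xy}=n$ for nearest neighbors.

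\emph{Chalker--Coddington model.} Take $V=(\bZ/L\bZ)^2$ with $L\geq 4$ even, $\cH_x=\bC^n$ and $S=T(\varphi)\otimes1$. Here $T(\varphi)=\cos\varphi\,S_\circlearrowleft+i\sin\varphi\,S_\circlearrowright$ is the operator of \cite[Section 2.2]{abj}, and the coins replace the random phases. The conductance between nearest neighbors is $\frac n2\cos^2\varphi$ or $\frac n2\sin^2\varphi$.

\emph{Band matrices.} Take a five-diagonal matrix of BB type \cite[Section 2.3]{abj} on a ring, tensored with the identity of $\bC^n$. If its reflection and transmission coefficients are bounded away from zero, then $c_{x,x+1}$ is at least a constant times $n$.

\section{Resistance and Random Matrix Statistics}\label{secmain}

Let $W$ be a unitary matrix of size $m$. Its \emph{rescaled spectrum} is the set of real $s$ such that $e^{-2\pi is/m}$ is an eigenvalue, counted with multiplicity. We denote by $\cN_W(t)$ the number of its points in $(0,t]$. For $W$ Haar distributed and $m\to\infty$, the rescaled spectrum converges to the sine process, whose correlation functions are
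\[
\det\left(\frac{\sin\pi(s_i-s_j)}{\pi(s_i-s_j)}\right)_{i,j=1}^k .
\]

\begin{thm}\label{main}
There are absolute constants $c,K>0$ such that every network with $\varrho\log|V|\leq c$ has the following properties.
\begin{enumerate}
\item For any orthonormal basis $\{\psi_j\}$ of eigenvectors of $U$,
\[
\bE\,\frac1N\sum_{j=1}^N\sum_{x\in V}\Big|\,\|\Pi_x\psi_j\|^2-\frac{n_x}N\Big|\leq KR^{1/3}.
\]
\item There is a Haar distributed unitary $W$ of size $m\geq1/R$, defined on the same probability space as $U$, such that for all $t>0$
\[
\bP\big(\cN_U(t)\neq\cN_W(t)\big)\leq K(1+t)R^{2/9}.
\]
\end{enumerate}
Along any sequence of such networks with $R\to0$, the rescaled spectrum of $U$ converges to the sine process, both in law and in the sense of weak convergence of all correlation functions.
\end{thm}

\begin{rems}
i) The hypothesis forces $R\to0$ as $|V|\to\infty$. Since $U$ and $e^{i\alpha}U$ have the same law, the statistics are the same at every quasi-energy.\\
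ii) The first statement concerns most eigenvectors, in the $l^1$ sense. In their range of validity, the works \cite{yy,er,d2,d3} also give uniform bounds on all bulk eigenvectors, which we do not obtain.
\end{rems}

The main ingredient is the following comparison between quantum and classical conductances.

\begin{thm}\label{ohm}
There is an absolute constant $c_0>0$ such that for every network, all nodes $x\neq y$ and all $\lambda\in[1,2]$,
\[
\bP\Big(g_{xy}\leq\frac1{\lambda\, r_{xy}}\Big)\leq|V|^6\lambda^{-c_0/\varrho}.
\]
\end{thm}

We first describe how to close one node continuously, and then prove Theorem \ref{ohm}. Section \ref{secdelay} converts conductance into information on stationary waves, and Section \ref{secproof} concludes.

\subsection{Continuous Closing of a Node}

Fix a node $w$, put $n=n_w$, and decompose $S$ with respect to $\cH_w\oplus\cH_w^\perp$:
\[
S=\begin{pmatrix}A&Y\\X&T\end{pmatrix},\qquad \ell=\|X\|^2=\|Y\|^2,\qquad\sigma=\|X\|_\infty^2=\|Y\|_\infty^2\leq\min(1,\ell).
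\]
Thus $\ell=n-\|A\|^2$ is the degree of $w$. For $a,b\neq w$ we write $X_a=\Pi_aX$ and $Y_b=Y\Pi_b$. Let $Z_\tau$ be an $n\times n$ matrix of independent complex Brownian motions, with $dZ_{ij}\,d\bar Z_{ij}=d\tau$. We shall use that $\Re\tr(dZ\,M)$ and $\Re\tr(dZ\,M')$ have covariation $\frac12\Re\tr(M^*M')\,d\tau$.

\begin{lem}\label{flow}
Suppose $\ell>0$. There is a continuous process of unitaries $S_\tau$, with $S_0=S$, such that
\begin{align}
d\|T_{ab}\|^2&=-2\Re\tr(dZ\,Y_bT_{ab}^*X_a)+\|X_a\|^2\|Y_b\|^2d\tau,\nonumber\\
d\|X_a\|^2&=-2\Re\tr(dZ\,AX_a^*X_a)-\ell\,\|X_a\|^2d\tau,\label{sde}\\
d\|Y_b\|^2&=-2\Re\tr(dZ\,Y_bY_b^*A)-\ell\,\|Y_b\|^2d\tau .\nonumber
\end{align}
Almost surely $\ell_\tau>0$ for all $\tau$, $\ell_\tau\to0$, and $T_\tau$ converges. Its limit $T_\infty$ has the law of $S^{\{w\}}$.
\end{lem}
{\bf Proof.} Let $\gamma_\tau$ solve the linear Stratonovich equation
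\[
d\gamma=\begin{pmatrix}0&dZ\\dZ^*&0\end{pmatrix}\circ\gamma,\qquad\gamma_0=1.
\]
We let it act on pairs $(\phi,\psi)\in\cH\oplus\cH$ through their components $(\phi_w,\psi_w)$. It preserves $\|\phi\|^2-\|\psi\|^2$, so it maps the graph of $S$ to the graph of a unitary $S_\tau$. Differentiating $\psi=S_\tau\phi$ gives $dS=dZ^*-S\circ dZ\,S$, or in It\^o form
\[
dS=dZ^*-S\,dZ\,S-\tfrac n2(\Pi_wS+S\Pi_w)\,d\tau .
\]
In particular
\[
dT=-X\,dZ\,Y,\qquad dX=-X(dZ\,A+\tfrac n2d\tau),\qquad dY=-(A\,dZ+\tfrac n2d\tau)Y,
\]
and (\ref{sde}) follows from It\^o's formula. The equation for $X$ is linear, so $X_\tau$ is $X_0$ times an invertible matrix, and $\ell_\tau>0$. Summing (\ref{sde}) over $a$ gives
\begin{equation}\label{dl}
d\ell=-2\Re\tr(dZ\,AX^*X)-\ell^2d\tau,
\end{equation}
whence $\bE\ell_\tau\leq1/\tau$. The bounded martingale $T_\tau$ converges almost surely. So does $\ell_\tau=N-n-\|T_\tau\|^2$, and its limit is zero.

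Let $C$ be a Haar coin independent of $Z$. The inverse of $\gamma_\tau$ maps the subspace $\{\phi_w=C\psi_w\}$ to $\{\phi_w=C'\psi_w\}$ for some unitary $C'$. Closing $S_\tau$ with $C$ is therefore the same as closing $S$ with $C'$. For $k\in U(n)$, the substitution $(Z,C)\to(kZ,kC)$ preserves the law and changes $C'$ into $kC'$. Hence $C'$ is Haar distributed, and $S_\tau^{\{w\}}$ has the law of $S^{\{w\}}$. Finally (\ref{mean}) gives
\[
\bE\|S_\tau^{\{w\}}-T_\tau\|^2=N-n-\bE\|T_\tau\|^2=\bE\ell_\tau\to0 .
\]
\ep

The drift in (\ref{sde}) is an infinitesimal star--mesh transformation, but the noise tends to increase resistances. To pay for it, we count the edges at $w$ with a reduced weight. With $\tilde v=v-v_w$, split the Dirichlet form of $S_\tau$ as $\cD^\circ+\cD^\star$, where
\[
\cD^\circ(v)=\frac12\sum_{a,b\neq w}\|T_{ab}\|^2(v_a-v_b)^2,\qquad\cD^\star(v)=\frac12\big(\|\tilde vX\|^2+\|Y\tilde v\|^2\big).
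\]
For a constant $\mu\geq1$ we define
\[
\cE=\cD^\circ+\chi(\ell)\,\cD^\star,\qquad\chi(\ell)=\int_0^1\frac{s\ell}{s\ell+\mu}\,ds=1-\frac\mu\ell\log\Big(1+\frac\ell\mu\Big).
\]
The function $\chi$ takes values in $(0,1)$, and its two expressions give
\begin{equation}\label{chi}
0\leq\chi'\leq\frac\chi\ell\leq\frac1\mu,\qquad\ell|\chi''|\leq2\chi',\qquad\ell(1-\chi)-\ell^2\chi'=\frac{\mu\ell}{\ell+\mu}\geq\frac\sigma2 .
\end{equation}
We denote by $r_{ab}(\tau)$ the effective resistances of the form $\cE$ at time $\tau$.

\begin{lem}\label{super}
One can fix the absolute constant $\mu$ so that the following holds. Let $a,b\neq w$ be distinct nodes and let $p\geq1$. The drift of $r_{ab}(\tau)^p$ is nonpositive whenever
\[
p\,r_{ab}(\tau)\leq1/\mu\qquad\hbox{and}\qquad r_{a'b'}(\tau)\leq1/\mu\quad\hbox{for all }a',b'\neq w .
\]
\end{lem}
{\bf Proof.} The constants $K$ in this proof do not depend on $\mu$. Under the hypotheses, $\cE$ is positive definite modulo constants. Let $\{h_k\}$ be an orthonormal basis for it, so that
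\[
\sum_k(h_k(y)-h_k(y'))^2=r_{yy'}\qquad(y,y'\in V).
\]
Let $v$ be the potential of the unit current from $a$ to $b$. Then $\cE(v)=r:=r_{ab}$, the function $v$ is harmonic at $w$, and $|\tilde v|\leq r$ by the maximum principle. We abbreviate $\cD^\star(v)$ to $D$.

For fixed functions $u$ and $v$, (\ref{sde}) and (\ref{dl}) show that the martingale part of $d\cE(u,v)$ is $-\Re\tr(dZ\,M(u,v))$, where
\begin{align*}
M(u,v)&=M^\circ(u,v)+\chi M^\star(u,v)+2\chi'\cD^\star(u,v)AX^*X,\\
M^\circ(u,v)&=Y\big(T^*u\tilde v+u\tilde vT^*-\tilde vT^*u-uT^*\tilde v\big)X,\\
M^\star(u,v)&=AX^*\tilde u\tilde vX+Y\tilde u\tilde vY^*A .
\end{align*}
Note that $M^\circ$ is unchanged if a constant is added to $u$. Let $\Delta$ be the drift of $\cE(v)$ at fixed $v$. Since $r$ is a matrix element of the inverse of $\cE$, It\^o's formula shows that the drift of $r^p$ equals
\begin{equation}\label{ito}
p\,r^{p-1}\Big(-\Delta+\frac12\sum_k\|M(h_k,v)\|^2+\frac{p-1}{4r}\|M(v,v)\|^2\Big).
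\end{equation}
We estimate the three terms in turn.

\emph{First term.} Put $\beta=\sum_y\|X_y\|^2\tilde v_y$ and $\beta'=\sum_y\|Y_y\|^2\tilde v_y$. Harmonicity at $w$ means $\beta+\beta'=0$. The drift of $\cD^\circ(v)$ is therefore
\[
\frac12\sum_{y,y'\neq w}\|X_y\|^2\|Y_{y'}\|^2(\tilde v_y-\tilde v_{y'})^2=\ell D-\beta\beta'\geq\ell D .
\]
The drift of $\cD^\star(v)$ is $-\ell D$. The quadratic variation of $\ell$ has density at most $2\sigma\ell$. Its covariation with $\cD^\star(v)$ has density at most $\sigma\|M^\star(v,v)\|_1\leq2\sigma D$ in modulus. By (\ref{chi}),
\[
\Delta\geq\big(\ell(1-\chi)-\ell^2\chi'\big)D-\big(\ell|\chi''|+2\chi'\big)\sigma D\geq\Big(\frac12-\frac4\mu\Big)\sigma D .
\]

\emph{Second term.} If real functions $u_k$ satisfy $\sum_ku_k(y)^2\leq\kappa$ at every node $y\neq w$, then for matrices $M_1,M_2$ of the appropriate sizes
\begin{equation}\label{hs}
\sum_k\|M_1u_kM_2\|^2\leq\kappa\min\big(\|M_1\|_\infty^2\|M_2\|^2,\ \|M_1\|^2\|M_2\|_\infty^2\big).
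\end{equation}
Each summand of $M^\circ$ and $M^\star$ has this form. The factor that contains $\tilde v$ has squared Hilbert--Schmidt norm at most $2D$, and the other factor has squared operator norm at most $\sigma$. In $M^\circ$ we take $u_k=h_k-h_k(a)$, for which $\kappa=1/\mu$ is admissible.

In $M^\star$ we have $u_k=\tilde h_k$ and $\kappa=\max_yr_{yw}$. To bound this, let $h$ be any function and $\bar h=\ell^{-1}\sum_{y\neq w}c_{yw}h(y)$. Then
\[
(h(w)-\bar h)^2\leq\frac{\cE(h)}{\chi\ell},\qquad(h(y)-\bar h)^2\leq\frac{\cE(h)}\mu\quad(y\neq w).
\]
Hence $\chi^2\kappa\leq2\chi/\ell+2/\mu\leq4/\mu$.

For the last part of $M$, note that $\sum_k\cD^\star(h_k,v)^2\leq D/\chi$, because $\chi\cD^\star\leq\cE$. Moreover $\|AX^*X\|^2\leq\sigma\ell$ and $\chi'^2\ell/\chi\leq1/\mu$. Altogether,
\[
\sum_k\|M(h_k,v)\|^2\leq\frac K\mu\,\sigma D .
\]

\emph{Third term.} Apply (\ref{hs}) to the single function $u=\tilde v$, with $\kappa=r^2$. Together with $D\leq\ell r^2$ and $\ell\chi'\leq1$, this gives $\|M(v,v)\|^2\leq Kr^2\sigma D$.

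As $pr\leq1/\mu$, the bracket in (\ref{ito}) is at most $(-\frac12+K/\mu)\,\sigma D$. This is nonpositive for large $\mu$. \ep

\subsection{Proof of Theorem \ref{ohm}}\label{secohm}

Put $p=1/(4\mu\varrho)$ and $c_0=1/(4\mu)$. The assertion is trivial for $p<1$, so we assume $p\geq1$. Observe that $2pR\leq1/\mu$. For a network $S'$ on a subset $V'\subset V$, with resistances $r'_{ab}$, let
\[
\Phi(S')=\sum_{\{a,b\}\subset V'}\big(r'_{ab}/r_{ab}\big)^p .
\]
Suppose $V'$ consists of $x$, $y$ and $j\geq1$ other nodes. Let $w$ be chosen uniformly among the latter, and let $S''$ be $S'$ closed at $w$. We claim that
\begin{equation}\label{step}
\bE\min\big(\Phi(S''),2^p\big)\leq\Big(1+\frac4j\Big)\min\big(\Phi(S'),2^p\big).
\end{equation}
We may assume $\Phi(S')<2^p$, so that all $r'_{ab}$ are less than $2R$. Run the process of Lemma \ref{flow} at $w$, starting from $S'$.

\emph{Reducing the weight of the edges at $w$.} By (\ref{degree}), $\ell_0\geq1/(2R)$. Hence $1-\chi(\ell_0)\leq2\mu\varrho=1/(2p)$ and $1/\chi(\ell_0)-1\leq1/p$. Let $\pi_w$ be the fraction of the energy of the unit current from $a$ to $b$ that is dissipated in the edges at $w$. Then $0\leq\pi_w\leq1$ and $\sum_{w\in V'}\pi_w=2$. Using the same current in Thomson's principle for $\cE$, we get
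\begin{equation}\label{discount}
r_{ab}(0)\leq r'_{ab}\Big(1+\frac{\pi_w}p\Big),\qquad r_{ab}(0)^p\leq(r'_{ab})^p\,(1+2\pi_w).
\end{equation}
Let $\Phi_\tau$ be the sum of $(r_{ab}(\tau)/r_{ab})^p$ over the pairs in $V'\setminus\{w\}$. By (\ref{discount}), the average of $\Phi_0$ over $w$ is at most $(1+4/j)\Phi(S')$.

\emph{Running the process.} Let $\zeta$ be the first time at which $\Phi_\tau\geq2^p$. Before $\zeta$, the resistances between nodes other than $w$ are less than $2R$. By Lemma \ref{super}, $\Phi_{\tau\wedge\zeta}$ is a nonnegative local supermartingale. As $\tau\to\infty$, the form $\cE$ converges to the Dirichlet form of $T_\infty$. Inverse resistances, being minima, are upper semicontinuous, so $\Phi(T_\infty)\leq\liminf_\tau\Phi_\tau$. Whether or not $\zeta$ is finite, we obtain
\[
\min\big(\Phi(T_\infty),2^p\big)\leq\liminf_{\tau\to\infty}\Phi_{\tau\wedge\zeta}.
\]
Since $T_\infty$ has the law of $S''$, Fatou's lemma proves (\ref{step}).

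Now close all nodes other than $x$ and $y$, in a uniformly random order that is independent of the coins. The result does not depend on the order. Initially $\Phi\leq|V|^2$, and $\prod_{j=1}^{|V|-2}(1+4/j)\leq|V|^4$. Thus
\[
\bE\min\big((g_{xy}r_{xy})^{-p},2^p\big)\leq|V|^6,
\]
and Markov's inequality concludes the proof. \ep

\subsection{The Wave at a Well Connected Node}\label{secdelay}

Let $S$ be a network on two nodes, written in blocks $A,X,Y,T$ as above. If the first node is closed with the coin $C$, the wave that reaches it from the second node is described by the matrix $\Psi=(1-AC)^{-1}Y$. When $\ell$ is large, this wave has a nearly deterministic total intensity, shared among many channels.

\begin{lem}\label{wave}
One has $\bE\|\Psi\|^2\leq n$. If $\ell\geq1$, then
\[
\bE\big|\,\|\Psi\|^2-n\big|+\bE\|\Psi\Psi^*\|\leq Kn\,\ell^{-1/3}.
\]
\end{lem}
{\bf Proof.} For $0\leq z<1$ let
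\[
F=(1-zAC)^{-1},\qquad\Gamma=F+F^*-1,\qquad\Psi_z=zFY,\qquad J=1-z^2A^*A .
\]
Since $YY^*=1-AA^*$,
\begin{equation}\label{gamma}
\Gamma=\Psi_z\Psi_z^*+(1-z^2)FF^*=F^*C^*JCF\geq0 .
\end{equation}
Terms of different degree in $C$ are orthogonal. Therefore $\bE\tr\Gamma=n$, and
\[
\bE\|\Psi_z\|^2=\sum_{k\geq0}z^{2k+2}\,\bE\|(AC)^kY\|^2\leq n .
\]
Letting $z\to1$ shows that $\Psi=\sum_k(AC)^kY$ in mean square and that $\bE\|\Psi\|^2\leq n$. As $(1-z^{k+1})^2\leq1-z^{2k+2}$, we also have
\begin{equation}\label{approx}
\bE\|\Psi-\Psi_z\|^2\leq n-\bE\|\Psi_z\|^2=(1-z^2)\,\bE\|F\|^2 .
\end{equation}

Next, $\bE|\tr(AC)^k|^2\leq k$. Indeed, by invariance we may take $A$ diagonal. The expectation is subharmonic in each diagonal entry, so it is largest when $A$ is unitary, and then it equals $\min(k,n)$, see \cite{de}. Choose $z$ such that $1-z^2=\ell^{1/3}/n$. It follows that
\begin{equation}\label{var}
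\operatorname{Var}(\tr\Gamma)\leq2\sum_{k\geq1}kz^{2k}\leq2n^2\ell^{-2/3}.
\end{equation}

To bound $\bE\|F\|^2$ we integrate by parts on $U(n)$. Let $E_{ij}$ be the matrix units, and $\partial_{ij}$ the complexified invariant vector fields given by $\partial_{ij}C=CE_{ij}$ and $\partial_{ij}C^*=-E_{ij}C^*$. Then
\[
\partial_{ij}F=(F-1)E_{ij}F,\qquad\partial_{ij}(F^*C^*)=-F^*E_{ij}F^*C^* .
\]
The expectation of $\sum_{i,j}\partial_{ij}\tr(E_{ji}FF^*C^*JC)$ vanishes. With (\ref{gamma}) and the rule $\sum_{i,j}\tr(E_{ji}M_1E_{ij}M_2)=\tr M_1\tr M_2$, this reads
\[
\bE\big[\tr F\,\tr\Gamma\big]=\bE\big[\|F\|^2\tr(F^*C^*JC)\big].
\]
Take real parts, and use $F+F^*=1+\Gamma\geq1$, $J\geq0$ and $\tr J\geq\ell$. By (\ref{var}) we get
\[
\ell\,\bE\|F\|^2\leq n^2+\bE(\tr\Gamma)^2\leq4n^2 .
\]
Now (\ref{gamma}), (\ref{approx}) and the Cauchy--Schwarz inequality give $\bE\|\Psi\Psi^*-\Gamma\|_1\leq8n\ell^{-1/3}$. The lemma follows from (\ref{var}) and $\bE\|\Gamma\|\leq2\,\bE\|F\|\leq4n\ell^{-1/2}$. \ep

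\subsection{Proof of Theorem \ref{main}}\label{secproof}

Fix a node $o$, and let $m=n_o$ and $B=V\setminus\{o\}$. If $c$ is small enough, then $R\leq1/2$ and $m\geq1/R\geq2$. Moreover, Theorem \ref{ohm} with $\lambda=2$ shows that for every $x\in B$
\begin{equation}\label{good}
\bP\big(g_{xo}\leq1/(2R)\big)\leq2^{-c_0/(2\varrho)}\leq KR^{1/3}.
\end{equation}

\noindent{\bf The eigenvalue equation at $o$.} Suppose $\xi$ is an eigenvector of the contraction ${\bf C}_BS_{BB}$ whose eigenvalue has modulus one. Then $\xi$ is an eigenvector of the adjoint as well, and unitarity forces $S_{oB}\xi=0$ and $\xi\perp\operatorname{Ran}({\bf C}_BS_{Bo})$. Thus $\xi$ is an eigenvector of ${\bf C}S={\bf C}U{\bf C}^{-1}$. We call these eigenvectors and their eigenvalues \emph{dark}. They do not depend on $C_o$, and the law of the dark eigenvalues is invariant under rotations.

For real $\theta$ and $u\in\cH_o$, the system
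\[
\psi=e^{i\theta}S\phi,\qquad\phi_B={\bf C}_B\psi_B,\qquad\phi_o=u
\]
has a unique solution with $\phi$ orthogonal to the dark eigenvectors, and this solution is analytic in $\theta$. Define a unitary $\Sigma(\theta)$ and nonnegative matrices $Q_x(\theta)$ on $\cH_o$ by
\[
\psi_o=\Sigma(\theta)u,\qquad\|\phi_x\|^2=\bra u,Q_x(\theta)u\ket,\qquad Q=\sum_{x\in V}Q_x\geq Q_o=1 .
\]
They are independent of $C_o$. Differentiating the system gives $\bra\psi,\psi'\ket=i\|\phi\|^2+\bra\phi,\phi'\ket$. The components in $B$ cancel, and we find the Wigner--Smith identity $\Sigma'=i\Sigma Q$. Consequently $W(\theta)=C_o\Sigma(\theta)$ satisfies
\begin{equation}\label{ws}
W'(\theta)=iW(\theta)Q(\theta).
\end{equation}
Its eigenphases are strictly increasing in $\theta$. The non-dark eigenvalues $e^{-i\theta}$ of $U$ correspond, with multiplicity, to the solutions of $W(\theta)u=u$, and the associated eigenvector is $\psi$.

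For $x\in B$, close the network $e^{i\theta}S$ at all nodes but $x$ and $o$. This network has the same resistances as $S$. In the notation of Section \ref{secdelay} we have $Q_x=\Psi^*\Psi$ almost surely, where $\ell$ is the quantum conductance between $x$ and $o$. We apply Lemma \ref{wave} conditionally on the coins other than $C_x$. On the exceptional event of (\ref{good}) we use only $\|Q_x\|\leq\tr Q_x$ and the first bound of that lemma. Since also $\|Q_o\|=\sqrt m\leq m\sqrt R$, we obtain for every $\theta$
\begin{equation}\label{delay}
\sum_{x\in V}\bE\big(|\tr Q_x(\theta)-n_x|+\|Q_x(\theta)\|\big)\leq\varepsilon N,\qquad\varepsilon=KR^{1/3}.
\end{equation}
By (\ref{ws}), the number of non-dark eigenvalues is $\frac1{2\pi}\int_0^{2\pi}\tr Q\,d\theta$. The expected number of dark ones is therefore at most $\varepsilon N$.

We shall use one more elementary fact. Let $P\geq0$ be a random $m\times m$ matrix whose law is invariant under unitary conjugation. Let $H$ be a fixed Hermitian matrix with traceless part $H^\circ$. By Schur's lemma for the adjoint representation, $\bE(\tr PH^\circ)^2\leq\|H^\circ\|^2\,\bE\|P\|^2/(m^2-1)$. Hence
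\begin{equation}\label{schur}
\bE|\tr PH|\leq\frac1m|\tr H|\,\bE\tr P+\frac2m\|H^\circ\|\big(\bE\|P\|^2\big)^{1/2}.
\end{equation}

\noindent{\bf Eigenvectors.} Choose analytic branches $\alpha_i(\theta)$ and $u_i(\theta)$ of the eigenphases and normalized eigenvectors of $W(\theta)$. By (\ref{ws}), $\alpha_i'=\bra u_i,Qu_i\ket$. Multiplying $C_o$ by an independent uniform phase $e^{i\alpha}$ does not change its law. For $f\geq0$, a change of variables gives
\begin{equation}\label{palm}
\int_0^{2\pi}\frac{d\alpha}{2\pi}\sum_{i,\theta:\ e^{i(\alpha_i(\theta)+\alpha)}=1}f(\theta,u_i)=\int_0^{2\pi}\frac{d\theta}{2\pi}\sum_i\bra u_i,Qu_i\ket f(\theta,u_i),
\end{equation}
where $\theta$ ranges over $[0,2\pi)$. For fixed $\theta$ and given the coins in $B$, the matrix $W(\theta)$ is Haar distributed. Its spectrum is thus simple, and a randomly selected eigenvector is uniform on the sphere, up to a phase.

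Apply (\ref{palm}) first to the indicator of the null set of those $\theta$ for which $W(\theta)$ has a multiple eigenvalue or $e^{-i\theta}$ is dark. This shows that almost surely every non-dark eigenvalue is a simple eigenvalue of $U$. The corresponding normalized eigenvector has weight $\bra u,Q_xu\ket/\bra u,Qu\ket$ at $x$. By (\ref{palm}) again, the non-dark eigenvectors contribute to $N$ times the left side of statement 1 the amount
\[
\int_0^{2\pi}\frac{d\theta}{2\pi}\sum_{x\in V}m\,\bE\Big|\Big\bra u,\Big(Q_x-\frac{n_x}NQ\Big)u\Big\ket\Big|,
\]
where $u$ is uniform on the sphere and independent of the $Q_x$. By (\ref{schur}) with $P=uu^*$ and by (\ref{delay}), this is at most $4\varepsilon N$. The dark eigenvectors contribute at most $2\varepsilon N$. Statement 1 follows.

\medskip
\noindent{\bf Eigenvalues.} We take $W=W(0)$ and $\theta=2\pi t/N$. A dark eigenvalue contributes to $\cN_U(t)$ with probability at most $\varepsilon t$. Let $\cN$ be the contribution of the others, and let $\arg$ take its values in $[0,2\pi)$. Counting the passages of the eigenphases through $2\pi\bZ$, we find
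\begin{align*}
2\pi\cN&=\int_0^\theta\tr Q(s)\,ds-\tr\arg W(\theta)+\tr\arg W,\\
2\pi\cN_W(t)&=N\theta-\tr\arg\big(e^{iN\theta/m}W\big)+\tr\arg W .
\end{align*}
The two middle terms are connected by the path $W_s=e^{iN(\theta-s)/m}W(s)$, $0\leq s\leq\theta$. It satisfies $\partial_sW_s=iW_sH(s)$ with $H=Q-N/m$. Given the coins in $B$, each $W_s$ is Haar distributed.

Let $0<\delta\leq1$. Choose a smooth probability density $\kappa\leq m/\delta$ on the circle, supported in the arc $\{e^{i\alpha}:|\alpha|\leq\delta/m\}$. Outside this arc, $\arg$ coincides with a smooth function on the circle whose derivative is $1-2\pi\kappa$. With probability at least $1-\delta$, neither $W_0$ nor $W_\theta$ has an eigenvalue in the arc. In that case
\[
\cN-\cN_W(t)=\int_0^\theta\tr\big(\kappa(W_s)H(s)\big)\,ds .
\]
We have $\bE\tr\kappa(W_s)=m/(2\pi)$ and $\bE\|\kappa(W_s)\|^2\leq m^2/(2\pi\delta)$. Also $\tr H=\tr Q-N$ and $\|H^\circ\|\leq\|Q\|$. By (\ref{schur}) and (\ref{delay}), the modulus of the integral has expectation at most $Kt\varepsilon\delta^{-1/2}$. Since $\cN-\cN_W(t)$ is an integer,
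\[
\bP\big(\cN_U(t)\neq\cN_W(t)\big)\leq\varepsilon t+\delta+Kt\varepsilon\delta^{-1/2}.
\]
The choice $\delta=R^{2/9}$ proves statement 2.

\medskip
\noindent{\bf End of the proof.} If $R\to0$, then $m\to\infty$, and statement 2 gives the joint convergence of the counts $\cN_U(t)$ to those of the sine process. By stationarity this is convergence in law. For the correlation functions it remains to bound the moments of $\cN_U(t)$. We use the argument of Combes, Germinet and Klein \cite{cgk}.

Multiplying ${\bf C}$ on the right by a diagonal matrix of independent uniform phases $\omega_e$, one for each basis vector $e$, does not change its law. Let $P$ be the spectral projection with $\tr P=\cN_U(t)$, where $t<N$. Let $\cN^e$ be the count obtained by replacing $\omega_e$ with an independent copy. This is a perturbation of rank one, so $\cN_U(t)-1\leq\cN^e$. Writing $(s)_k=s(s-1)\cdots(s-k+1)$, we get
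\[
(\cN_U(t))_k\leq\sum_e\bra e,Pe\ket\,(\cN^e)_{k-1}.
\]
The average of $\bra e,Pe\ket$ over $\omega_e$ is $t/N$, because $\bra e,U^je\ket$ has average zero for $j\neq0$. By induction, $\bE(\cN_U(t))_k\leq t^k$ for all $k$. \ep

\section{Applications}\label{app}

\subsection{Quantum Walks, Chalker--Coddington Model and Band Matrices}

\begin{cor}
Consider one of the models of Section \ref{examples}, with $\varphi\in(0,\pi/2)$ fixed in the Chalker--Coddington case. There is a constant $K$ such that, if $L\to\infty$ and $n$ satisfies (\ref{thresholds}), then the left side of statement 1 of Theorem \ref{main} tends to zero and the rescaled spectrum converges to the sine process.
\end{cor}
{\bf Proof.} The largest resistance of the torus with unit conductances is of order $L$, $\log L$ or $1$, according as $d=1$, $d=2$ or $d\geq3$. By Rayleigh monotonicity, $R$ is at most a constant times this quantity divided by $n$. Hence (\ref{thresholds}) implies $\varrho\log|V|\leq c$. \ep

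\begin{rems}
i) For $d=1$ the transition is predicted at $n\asymp L$ \cite{fm}. For $d=2$, equidistribution is expected to fail when $n\ll\log L$ \cite{ef}. In both cases (\ref{thresholds}) misses the prediction by a factor $\log L\log\log L$.\\
ii) No lattice structure is needed. Consider the walk on a $q$-regular graph, with one channel per oriented edge and coins in $U(q)$. If the simple random walk has spectral gap $\gamma$, then $R\leq2/(\gamma q)$. For fixed $\gamma$, Theorem \ref{main} thus applies as soon as $q\geq K\log|V|\log\log|V|$.
\end{rems}

\subsection{Escape Probabilities on $\bZ^d$}

Start the quantum walk of Section \ref{examples} at the origin of $\bZ^d$, in a uniformly random coin state. As in \cite{bgvw}, monitor it: after each step, measure whether it is at the origin, outside $\Lambda=\{|x|_\infty<L\}$, or neither. Let $P_{\rm q}$ be the probability that it is found outside $\Lambda$ before it is found at the origin. Let $P_{\rm cl}$ be the same probability for the simple random walk.

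\begin{cor}
Let $n\to\infty$, with $\log L=o(n/\log n)$ if $d\geq3$, and $\log L=o(\sqrt{n/\log n})$ if $d=2$. Then $\bE P_{\rm q}\geq(1-o(1))P_{\rm cl}$.
\end{cor}
{\bf Proof.} Embed $\Lambda$ in a torus of side $2L+2$ and merge the sites outside $\Lambda$ into one node $o$. Then $P_{\rm cl}=1/(2dn\,r_{0o})$ and $\varrho\log|V|\to0$. With $B=\Lambda\setminus\{0\}$, the amplitudes of escape at time $t$ are the Fourier coefficients of $((e^{i\theta}S)^B)_{o0}\,C_0$. Parseval's identity gives $\bE P_{\rm q}=\bE g_{0o}/(2dn)$. Now apply Theorem \ref{ohm} with $\lambda=1+(\varrho\log|V|)^{1/2}$. \ep

\subsection{Absolutely Continuous Spectrum on $\bZ^d$}

Let each bond $e$ of $\bZ^d$ carry $n_e\geq1$ channels, and put $\cH_x=\bigoplus_{e\ni x}\bC^{n_e}$. Let $S$ exchange, for every bond $e$, the copies of $\bC^{n_e}$ at its two ends. The coins are again independent and Haar distributed, so they do not approach any limit at infinity.

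\begin{thm}\label{ac}
Let $d\geq3$ and $\epsilon>0$. Assume that $n_e\geq(\log|x|)^{2+\epsilon}$ for all $x\in e$ with $|x|$ large. Then, almost surely, the absolutely continuous spectrum of $U=S{\bf C}$ is the whole unit circle.
\end{thm}
{\bf Proof.} Let $\Lambda_k=\{|x|_\infty\leq2^k\}$, and fix large integers $k_0<J$. We form a finite network by merging $\Lambda_{k_0}$ into one node $s$, and the outer ends of the bonds that leave $\Lambda_J$ into one node $o$. Let $g_J$ be the quantum conductance between $s$ and $o$. We first show that
\begin{equation}\label{gj}
\bP(g_J\leq2\mu)\leq\delta(k_0),
\end{equation}
where $\delta(k_0)$ does not depend on $J$ and tends to zero as $k_0\to\infty$.

We close the shells $\Lambda_{k+1}\setminus\Lambda_k$ for $k=k_0,\dots,J-1$, each in random order. The channels of a bond are affected neither by the closing of other nodes nor by the process of Lemma \ref{flow} at other nodes. Every site $a\notin\Lambda_k$ is the apex of an orthant that avoids $\Lambda_k$, and orthants are transient. Hence, as long as no node outside $\Lambda_k$ has been touched,
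\begin{equation}\label{anchor}
r_{ao}\leq R_k:=Kk^{-2-\epsilon}\qquad(a\notin\Lambda_k).
\end{equation}
In the same way, $r_{so}\leq R_{k_0}$ initially. Put $p_k=1/(4\mu R_k\log(2+1/R_k))$. When $j$ nodes of the shell $\Lambda_{k+1}\setminus\Lambda_k$ are still open, let
\[
\Phi=2\mu\,r_{so}\prod_{i=1}^j\Big(1+\frac2{ip_k}\Big)+\sum_a\Big(\frac{r_{ao}}{2R_k}\Big)^{p_k}\prod_{i=1}^j\Big(1+\frac4i\Big),
\]
where $a$ runs over these nodes. Suppose $\Phi<1$. Then $r_{so}<1/(2\mu)$, and $r_{ao}<2R_k$ in the shell. Beyond the shell, $r_{ao}\leq R_{k+1}$ by (\ref{anchor}). For large $k_0$ the triangle inequality now gives the hypotheses of Lemma \ref{super}, with exponent $1$ for $r_{so}$ and exponent $p_k$ for $r_{ao}$. Every open node of the shell has degree at least $1/(2R_k)$, so (\ref{discount}) holds with $p=p_k$. On average over the next node $w$, it multiplies $r_{so}$ by at most $1+2/(jp_k)$, and each $r_{ao}^{p_k}$ by at most $1+4/j$. The proof of (\ref{step}), with the process stopped when $\Phi$ reaches $1$, thus shows that $\bE\min(\Phi,1)$ does not increase when $w$ is closed.

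Let $u_k$ be the value of $\bE\min(2\mu r_{so},1)$ before the shell $\Lambda_{k+1}\setminus\Lambda_k$ is closed. This shell has at most $K2^{kd}$ nodes. Using (\ref{anchor}) at the start of the shell, we get
\[
u_{k+1}\leq e^{Kk/p_k}u_k+2^{Kk-p_k},\qquad u_{k_0}\leq2\mu R_{k_0}.
\]
Since $p_k\geq k^{2+\epsilon/2}$ for large $k$, the series $\sum_kk/p_k$ and $\sum_k2^{Kk-p_k}$ converge. This proves (\ref{gj}), because its left side is at most $u_J$. The same bound holds with $e^{i\theta}S$ in place of $S$.

Now let $B=\bZ^d\setminus\Lambda_{k_0}$. For $|z|<1$, consider the contraction
\[
A(z)=zS_{ss}+z^2S_{sB}{\bf C}_B(1-zS_{BB}{\bf C}_B)^{-1}S_{Bs}.
\]
The compression of $(1-zU)^{-1}$ to $\cH_s$ is $F=(1-A(z){\bf C}_s)^{-1}$. The absolutely continuous part of the compressed spectral measure therefore has the density $F(1-AA^*)F^*$ at $e^{-i\theta}$, where $F$ and $A$ stand for the boundary values at $e^{i\theta}$. For almost every $\theta$, this density is nonzero if $A(e^{i\theta})$ is not unitary.

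Averaging the power series of $A(z)$ over the coins outside $\Lambda_J$ removes the paths that leave $\Lambda_J$. Hence, for almost every $\theta$, the conditional expectation of $A(e^{i\theta})$ given the coins in $\Lambda_J$ is the $ss$ block of the closed finite network built from $e^{i\theta}S$. By martingale convergence, $\tr(1-AA^*)=\lim_Jg_J$ almost surely. By (\ref{gj}), this limit is positive with probability at least $1-\delta(k_0)$. Let $k_0\to\infty$ and apply Fubini's theorem. Almost surely, for almost every $\theta$, the absolutely continuous density of some box is nonzero. \ep

\end{document}
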